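\documentclass{amsart}

\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}

\numberwithin{equation}{section}

\def\mr{\mathbb{R}}
\def\mz{\mathbb{Z}}
\def\mc{\mathbb{C}}
\def\mh{\mathbb{H}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Lacunary laminations and positivity]{Lacunary laminations and positivity on compact complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, in every closed almost complex manifold, holomorphically immersed compact Riemann surface laminations which pass through each point in each complex direction. We obtain them by rolling the manifold along a lacunary series. We then use these laminations in place of compact curves and extend the criteria of Kleiman and of Boucksom, Demailly, P\u{a}un and Peternell to all compact complex manifolds: a $(1,1)$-class is nef if and only if it is negative on no lamination, and pseudo-effective if and only if it is negative on no covering lamination.
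\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Compact curves have been the basic test for positivity in algebraic geometry since the work of S. Kleiman \cite{Kl}, who proved that a line bundle on a projective manifold is a limit of ample ones exactly when it has negative degree on no curve. Boucksom, Demailly, P\u{a}un and Peternell later showed in \cite{BDPP} that it is pseudo-effective exactly when it has negative degree on no covering family of curves; a version for transcendental classes on projective manifolds is due to Witt Nystr\"om \cite{WN}. Both positivity notions make sense on every compact complex manifold (see \cite{DPS}), but both criteria fail there, since a general torus or $K3$ surface has no curves at all. The known substitutes use other test objects. Demailly and P\u{a}un \cite{DP} describe the K\"ahler cone of a K\"ahler manifold through subvarieties of all dimensions, while the duality theorems of Sullivan \cite{Su}, Harvey and Lawson \cite{HL} and Lamari \cite{La} use positive currents and Gauduchon metrics. Holomorphic discs are always available, and by the work of Poletsky \cite{Po}, Bu and Schachermayer \cite{BS} and Rosay \cite{Ro} they compute plurisubharmonic envelopes; but they have a boundary and come with no bound on their geometry.

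Compact \emph{Riemann surface laminations} lie between compact curves and currents: their leaves are complete curves of bounded geometry, and the maximum principle holds on them. Holomorphic maps from such laminations to projective spaces were constructed by Ghys \cite{Gh}, Gromov \cite{Gr} and Deroin \cite{De2}, and further examples were given by Forn{\ae}ss, Sibony and Wold \cite{FSW}. In \cite{De1} Deroin found laminations in $\mathbb{CP}^2$ which are holomorphic for specially chosen almost complex structures. These constructions rely on projective geometry or on the freedom to change the structure of the target. To our knowledge, it was not known whether an arbitrary compact complex manifold receives a non-constant holomorphic map from a compact lamination.

In this paper we show that it always does, even when the complex structure is not integrable, and that there are enough such maps to restore both criteria.

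We call \emph{laminated curve} a holomorphic map from a compact lamination. After recalling the basic facts on these objects, we study a lacunary series with values in $\mc^n$ and roll an almost complex manifold along it. The resulting surfaces are almost holomorphic, and in Theorem \ref{teo:correction} we correct them. This gives:

\begin{teo}\label{teo:A}
Let $X$ be a closed connected almost complex manifold. There exist a compact Riemann surface lamination $L$ and a continuous map $F:L\to X$ which is a holomorphic immersion on each leaf and such that every complex line in $TX$ is tangent to the image of a leaf.
\end{teo}

In particular, through each point of $X$ and in each complex direction there passes a complete immersed holomorphic curve with bounded second fundamental form. The construction depends on a Hermitian metric and on a small parameter. We prove in Theorem \ref{teo:gauduchon} that, as the parameter goes to zero, the laminations converge as currents to the Gauduchon form of the metric.

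In the last section we turn to complex manifolds. We say that a form $\alpha$ is \emph{negative} on a laminated curve $F:L\to X$ if $F^*\alpha+dd^cu<0$ along the leaves for some function $u$ on $L$; when $L$ is a compact Riemann surface this means that $\int_LF^*\alpha<0$. We prove the following two results.

\begin{teo}\label{teo:B}
Let $X$ be a compact connected complex manifold. A real Bott--Chern class of type $(1,1)$ fails to be pseudo-effective if and only if it is negative on an immersed laminated curve whose image is the whole of $X$.
\end{teo}

\begin{teo}\label{teo:C}
Let $X$ be a compact connected complex manifold. A real Bott--Chern class of type $(1,1)$ fails to be nef if and only if it is negative on a laminated curve in $X$.
\end{teo}

No K\"ahler hypothesis is made. Both statements hold also for forms which are not closed, and this yields a Seshadri criterion for K\"ahler classes (Corollary \ref{cor:seshadri}). The laminations of Theorem \ref{teo:A} are immersed, and we do not prove that they can be embedded.

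\section{Laminated curves}\label{sec:lam}

In this section we fix our terminology on laminations; we refer to \cite{Gh} for a general account. Manifolds are smooth and connected, and $(X,J)$ always denotes a closed almost complex manifold of real dimension $2n>0$. We put $d^c\varphi=-d\varphi\circ J$, so that on $\mc$ we have $dd^c\varphi=\Delta\varphi\,dx\wedge dy$, where $\Delta=\partial_x^2+\partial_y^2$.

\begin{defi}
A \emph{compact Riemann surface lamination} is a non-empty compact metrizable space $L$ covered by charts $T\times V$, where $T$ is a topological space and $V\subset\mc$ is a disc, whose transition maps have locally the form $(t,z)\mapsto(\tau(t),h(t,z))$ with $h$ holomorphic in $z$. The sets $\{t\}\times V$ are the \emph{plaques}, and they glue together to form the \emph{leaves}. A map defined on $L$ is \emph{of class $C^2$} if its derivatives of order at most $2$ along the plaques exist and are continuous in $(t,z)$.
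\end{defi}

All differential forms on $L$ are forms along the leaves.

\begin{defi}[Laminated curve]
A \emph{laminated curve} in $X$ is a map $F:L\to X$ of class $C^2$, defined on a compact Riemann surface lamination and holomorphic on each leaf. It is \emph{immersed} if $F$ is an immersion on each leaf, and \emph{covering} if $F(L)=X$. A smooth real $2$-form $\alpha$ on $X$ is \emph{negative} on $F$ if there is a real function $u$ of class $C^2$ on $L$ such that $F^*\alpha+dd^cu<0$ at every point.
\end{defi}

Since $F^*dd^c\varphi=dd^c(\varphi\circ F)$, negativity is not affected if we add $dd^c\varphi$ to $\alpha$. It can also be expressed in terms of degrees. A \emph{harmonic current} on $L$ is a non-zero linear functional $\Theta$ on the space of continuous real $2$-forms which is non-negative on non-negative forms and vanishes on $dd^cu$ for each $u$ of class $C^2$. The following lemma goes back to Sullivan \cite{Su} and Garnett \cite{Ga}.

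\begin{lemma}\label{lem:HB}
A continuous real $2$-form $\beta$ on $L$ satisfies $\beta+dd^cu<0$ for some $u$ of class $C^2$ if and only if $\Theta(\beta)<0$ for every harmonic current $\Theta$. Moreover, harmonic currents exist on every $L$.
\end{lemma}
\begin{proof}
The condition is clearly necessary. If the affine space $\{\beta+dd^cu\}$ misses the open convex cone of negative forms, the Hahn--Banach theorem gives a non-zero functional which is non-positive on the cone and non-negative on the affine space. It is a harmonic current with $\Theta(\beta)\geq0$. Since $dd^cu\geq 0$ at a minimum of $u$, this applies to $\beta=0$.
\end{proof}

\section{Lacunary curves}\label{sec:flat}

In this section we study the flat model of our construction. We suppose $n\geq2$ and let $q$ be a large integer, to be fixed in Proposition \ref{prop:inverse}. Throughout the section the letters $C$, $C_k$ denote constants which do not depend on $q$.

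Let $\mh=\{z=x+iy\ |\ y>0\}$ and let $\Gamma$ be the group of the maps $\gamma(z)=q^{nm}z+t$, with $m\in\mz$ and $t\in\mr$. It acts on $\mh$ freely, properly and cocompactly, and preserves the operators
$$D_1=y\partial_x,\qquad D_2=y\partial_y,\qquad \cD=D_2-iD_1=-2iy\,\partial_{\bar z}.$$
For a function $f$ on $\mh$, let $\|f\|_k$ be the supremum, over $x_0+iy_0\in\mh$, of the H\"older $C^{k,1/2}$-norm of $v\mapsto f(x_0+y_0v)$ on the disc $|v-i|\leq\frac14$. We call \emph{unit discs} the images of this disc under the maps $v\mapsto x_0+y_0v$. The norms $\|\cdot\|_k$ are $\Gamma$-invariant.

Consider the solenoid
$$\Sigma=\{\theta\in(\mr/2\pi\mz)^{\mz}\ |\ \theta_{j+1}=q\theta_j\ \text{for all}\ j\}.$$
For $j\in\mz$, let $e_j$ be the vector of the standard basis of $\mc^n$ whose index is congruent to $j$ modulo $n$.

\begin{defi}[Lacunary curve]
For $\theta\in\Sigma$ and $z\in\mh$ we put
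$$E_j(z)=e^{i(\theta_j+q^jz)},\qquad w_\theta(z)=\sum_{j\in\mz}E_j'(z)\,e_j,\qquad a_\theta=y\,w_\theta.$$
A primitive of $w_\theta$ is called a \emph{lacunary curve}.
\end{defi}

We usually omit the index $\theta$. As $y$ decreases, the tangent line of a lacunary curve comes close to each coordinate axis in turn. The use of interlaced lacunary series to bound a derivative from both sides is due to Ramey and Ullrich \cite{RU}.

The group $\Gamma$ acts continuously on the right on $\Sigma$ by $(\theta\gamma)_{j+nm}=\theta_j+q^jt$. The function $E_j\circ\gamma$ of $\theta$ is then the function $E_{j+nm}$ of $\theta\gamma$, so that $a_{\theta\gamma}=a_\theta\circ\gamma$.

We call \emph{bands} the sets $B_j=\{1\leq q^jy\leq6\}$, and we put $r_j=a-yE_j'e_j$.

\begin{lemma}\label{lem:bands}
If $q$ is large enough, the following hold for all $\theta$:
\begin{enumerate}
\item $w$ is holomorphic and $\|a\|_k\leq C_k$ for each $k$;
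\item $|a|\geq\frac1{3q}$ everywhere;
\item if $f$ is supported in $B_j$, then $\|f/(yE_j')\|_1\leq C\|f\|_1$ and $\|fr_j\|_1\leq\frac Cq\|f\|_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $s_j=q^jy$. Then $y|E_j'|=s_je^{-s_j}\leq\min(s_j,s_j^{-1})$. Hence the series converges locally uniformly and $|w|\leq C/y$, and (1) follows from the Cauchy estimates.

Given $y$, choose $j$ so that $s=s_j$ lies in $(q^{-1},1]$. The component of $a$ along $e_j$ has modulus at least
$$s\Big(e^{-1}-\sum_{m\geq1}q^{-nm}-\sum_{m\geq1}q^{nm}\exp(-q^{nm-1})\Big).$$
Since $n\geq2$, both sums tend to $0$ as $q\to\infty$. This proves (2).

A unit disc which meets $B_j$ lies in $\{\frac35\leq s_j\leq10\}$. On the larger strip $\{\frac12\leq s_j\leq12\}$ we have $|yE_j'|^{-1}\leq C$ and $|r_j|\leq\sum_{l\neq j}\min(s_l,s_l^{-1})\leq C/q$. The Cauchy estimates, applied to the holomorphic functions $1/E_j'$ and $r_j/y$, give (3).
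\end{proof}

We will work with families of functions. Let $Z$ be a compact metric space equipped with a continuous right action of $\Gamma$ and a continuous equivariant map to $\Sigma$. We denote by $\cB^k$ the Banach space of the continuous functions $f$ on $Z\times\mh$, with values in a given finite-dimensional vector space, such that
$$f(\zeta\gamma,z)=f(\zeta,\gamma z)\quad\text{and}\quad\|f\|_k:=\sup_{\zeta\in Z}\|f(\zeta,\cdot)\|_k<\infty.$$
By the Arzel\`a--Ascoli theorem, the derivatives in $z$ of order at most $k$ of such a function are continuous on $Z\times\mh$. For instance, $a\in\cB^k$ for each $k$.

\subsection{The linearized equation}

The operator $\cD$ has no bounded right inverse: for instance, $\cD\xi=1$ has no bounded solution, as one sees by averaging in $x$. The key point of the paper is that a right inverse appears once we let the conformal structure of the curve vary. This adds a term $\nu a$ to the equation, with which an error in the direction $e_j$ can be absorbed on the band $B_j$. Each component of the equation then has to be solved only on a strip joining two bands.

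\begin{prop}\label{prop:inverse}
If $q$ is large enough in terms of $n$, there is a bounded linear operator
$$R:\cB^1(\mc^n)\to\cB^2(\mc^n)\times\cB^1(\mc),$$
whose norm is bounded independently of $Z$, such that $(\xi,\nu)=R\eta$ satisfies $\cD\xi-\nu a=\eta$.
\end{prop}
\begin{proof}
We build an approximate right inverse in two steps.

{\bf Step 1.} Fix a smooth non-decreasing function $h$ on $\mr$ which equals $0$ on $(-\infty,3]$ and $1$ on $[4,\infty)$, and put
$$\chi_j=h(q^{j+n}y)-h(q^jy),\qquad\psi_j=h(q^{j+n}y+2)-h(q^jy-2).$$
The norms of these functions are bounded independently of $q$ and $j$. The $\chi_j$ with $j$ in a given class modulo $n$ add up to $1$. The function $\psi_j$ equals $1$ on the support of $\chi_j$, it is supported in $\{q^{-j-n}\leq y\leq6q^{-j}\}$, and $D_2\psi_j$ is supported in $B_j\cup B_{j+n}$.

Let $\eta_j$ be the component of $\eta$ along $e_j$. For each $\zeta$ we define, by convolution on $\mc$,
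$$u_j=K_j*\frac{i\chi_j\eta_j}{2y},\qquad K_j(z)=\frac{\exp(-q^{2j}z^2)}{\pi z}.$$
Since $K_j$ is a fundamental solution of $\partial_{\bar z}$, we have $\cD u_j=\chi_j\eta_j$. We claim that
\begin{equation}\label{eq:sup}
|u_j|\leq C(\log q)^2\sup|\eta|\qquad\text{on }\{0<q^jy\leq20\}.
\end{equation}
By rescaling we may take $j=0$. For $0<|t|\leq20$ we have
$$\int_{\mr}|K_0(x+it)|\,dx\leq C\int_{\mr}\frac{e^{-x^2}}{|x+it|}\,dx\leq C\big(1+\big|\log|t|\big|\big).$$
Hence
$$|u_0(x+iy)|\leq C\sup|\eta|\int_{q^{-n}}^4\big(1+\big|\log|y-t|\big|\big)\frac{dt}t.$$
The part of the last integral where $|y-t|\geq q^{-n}$ is at most $C(\log q)^2$. On the remaining part we use $1/t\leq q^n$ and get at most $C\log q$. This proves \eqref{eq:sup}.

By the interior Schauder estimate for $\partial_{\bar z}$, the rescaled $C^{2,1/2}$-norm of $u_j$ is then at most $C(\log q)^2\|\eta\|_1$ on each unit disc meeting the support of $\psi_j$. For large $q$, a unit disc meets at most $n+2$ of these supports. Therefore
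$$\xi=\sum_j\psi_ju_je_j\qquad\text{satisfies}\qquad\|\xi\|_2\leq C(\log q)^2\|\eta\|_1.$$

{\bf Step 2.} Since $e_{j-n}=e_j$, we have
$$\cD\xi=\eta+\sum_j(D_2\psi_j)u_je_j=\eta+\sum_jb_je_j,$$
where $b_j$ equals $(D_2\psi_j)u_j+(D_2\psi_{j-n})u_{j-n}$ on $B_j$ and vanishes elsewhere. By Step 1, $\|b_j\|_1\leq C(\log q)^2\|\eta\|_1$. We put
$$\nu=\sum_j\frac{b_j}{yE_j'},\qquad\text{so that}\qquad\cD\xi-\nu a=\eta-\sum_j\frac{b_j}{yE_j'}\,r_j.$$
Call $N\eta$ the last sum. By Lemma \ref{lem:bands}(3),
$$\|\nu\|_1\leq C(\log q)^2\|\eta\|_1,\qquad\|N\eta\|_1\leq\frac{C(\log q)^2}{q}\|\eta\|_1.$$
The functions $\xi$ and $\nu$ are continuous on $Z\times\mh$ by dominated convergence. They are $\Gamma$-invariant, because an element of $\Gamma$ only shifts the index $j$ by a multiple of $n$ in all our formulas. Thus $R_0\eta=(\xi,\nu)$ defines a bounded operator with values in $\cB^2\times\cB^1$. For large $q$ we have $\|N\|\leq\frac12$, and we take $R=R_0(\mathrm{Id}-N)^{-1}$.
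\end{proof}

For the rest of the paper we fix $q$ so that Lemma \ref{lem:bands} and Proposition \ref{prop:inverse} hold.

\subsection{Distribution of the tangent lines}

We now show that the tangent lines of a lacunary curve are isotropically distributed, up to the Laplacian of a bounded function. We regard vectors as columns and denote the adjoint by a star. Put
$$\sigma=\frac1n\sum_jy^2|E_j'|^2.$$
This function of $y$ is $\Gamma$-invariant and belongs to each $\cB^k$. Keeping only the term with $q^jy\in(q^{-1},1]$, we see that $\sigma\geq1/(8nq^2)$.

\begin{lemma}\label{lem:potential}
There is a function $U$ on $\Sigma\times\mh$, with values in the Hermitian $n\times n$ matrices and belonging to each $\cB^k$, such that $y^2\Delta U=aa^*-\sigma I$.
\end{lemma}
\begin{proof}
We have $ww^*=\sum_{j,l}E_j'\overline{E_l'}\,e_je_l^*$, and the series converges absolutely. For $j>l$ let
$$U_{jl}=E_j\overline{E_l}-\frac{E_j}{E_l}=\frac{E_j}{E_l}\big(e^{-2q^ly}-1\big).$$
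Then $\Delta U_{jl}=4E_j'\overline{E_l'}$, because $E_j/E_l$ is holomorphic. Moreover $|U_{jl}|\leq2q^ly\,e^{-q^jy/2}$, so that $\sum_{j>l}|U_{jl}|\leq C\sum_jq^jy\,e^{-q^jy/2}\leq C$.

For the diagonal terms, note that the matrices $e_je_j^*-\frac1nI$ add up to zero over a period. Hence they can be written as $M_j-M_{j-1}$, where $(M_j)$ is an $n$-periodic sequence of real diagonal matrices. The functions $|E_j|^2-|E_{j+1}|^2$ are positive and add up to $1$, and summation by parts gives
$$\Delta\sum_j\big(|E_j|^2-|E_{j+1}|^2\big)M_j=4\sum_j|E_j'|^2\Big(e_je_j^*-\frac1nI\Big).$$
We define $U$ by
$$4U=\sum_j\big(|E_j|^2-|E_{j+1}|^2\big)M_j+\sum_{j>l}\big(U_{jl}\,e_je_l^*+\overline{U_{jl}}\,e_le_j^*\big).$$
The series converge locally uniformly, so $U$ is continuous. It is bounded and $\Gamma$-invariant, and it solves the required equation. The bounds on its derivatives follow from the interior estimates for $\Delta$.
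\end{proof}

\section{Lacunary curves and almost complex structures}\label{sec:ac}

In this section we transfer the lacunary curves to $X$ and prove Theorem \ref{teo:A}. If $n=1$ one can take $L=X$, so we suppose $n\geq2$. We fix a Hermitian metric $g$ on $X$, with fundamental form $\omega=g(J\cdot,\cdot)$, and a connection on $TX$ preserving $g$ and $J$. Constants may now depend on these data and on $q$, but not on the small parameter $\delta>0$.

Let $\pi:P\to X$ be the bundle of unitary frames $p:\mc^n\to T_{\pi(p)}X$. It is a closed manifold. The tautological form $\vartheta=p^{-1}\circ d\pi$ and the connection form make up a $1$-form
$$\kappa:TP\to\mc^n\oplus\mathfrak u(n)$$
which is an isomorphism on each tangent space. We use it to equip $P$ with a Riemannian metric, and we view $\mc^n$ as a subspace of $\mc^n\oplus\mathfrak u(n)$. There is a smooth family of real bilinear maps $S_p$ such that $d\kappa=S_p(\kappa\,\cdot,\kappa\,\cdot)$ at each $p\in P$.

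\subsection{Rolling along a lacunary curve}

We use Cartan's development, as in the Eells--Elworthy--Malliavin construction of Brownian motion (see \cite{El}), along all the vertical lines of $\mh$ at once.

\begin{defi}
A \emph{development} of $\theta\in\Sigma$ is a smooth map $\Phi:\mh\to P$ such that $\kappa(D_2\Phi)=i\delta a_\theta$ and $\kappa(D_1\Phi)$ is bounded.
\end{defi}

The second condition says that the horizontal lines are mapped to strong unstable curves, and the proof below follows the usual construction of such curves.

\begin{prop}\label{prop:dev}
Let $\delta$ be small enough. For each $(\theta,p)\in\Sigma\times P$ there is a unique development $\Phi$ of $\theta$ with $\Phi(i)=p$. It depends continuously on $(\theta,p)$ in the topology of smooth convergence on compact sets, and for each $k$
\begin{equation}\label{eq:dev}
\|\kappa(D_1\Phi)-\delta a\|_k\leq C_k\delta^2.
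\end{equation}
\end{prop}
\begin{proof}
On each vertical line, $\kappa(\partial_y\Phi)=i\delta w$ is an ordinary differential equation on the closed manifold $P$. Given $Y>1$, solve it on the line $x=0$ with value $p$ at $y=1$, and call $p_Y$ the value at $y=Y$. Let $\Phi^Y$ be the smooth map on $\{0<y\leq Y\}$ which solves the equation on every vertical line and equals $p_Y$ on $\{y=Y\}$. Then $\Phi^Y(i)=p$.

Write $\kappa(\partial_x\Phi^Y)=\delta w+f$. Pulling back $d\kappa$ and using $\partial_yw=i\partial_xw$, we get
\begin{equation}\label{eq:ode}
\partial_yf=-S_{\Phi^Y}(\delta w+f,\,i\delta w),\qquad f=-\delta w\ \text{ on }\{y=Y\}.
\end{equation}
Since $|w|\leq C/y$, for small $\delta$ the linear map $S_{\Phi^Y}(\cdot,i\delta w)$ has norm at most $\frac1{2y}$. We claim that, for each $k\geq0$,
\begin{equation}\label{eq:gronwall}
y^{k+1}|\partial_x^kf|\leq C_k\big(\delta^2+\delta(y/Y)^{1/2}\big).
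\end{equation}
Suppose that this is known for all orders $l<k$, so that $\partial_x^l\kappa(\partial_x\Phi^Y)=O(\delta y^{-l-1})$ for these $l$. Differentiating \eqref{eq:ode} $k$ times in $x$, we obtain
$$|\partial_y\partial_x^kf|\leq\frac{|\partial_x^kf|}{2y}+\frac{C_k\delta^2}{y^{k+2}},$$
and $|\partial_x^kf|\leq C_k\delta Y^{-k-1}$ on $\{y=Y\}$. By Gronwall's inequality,
$$|\partial_x^kf|\leq\frac{C_k\delta}{Y^{k+1}}\Big(\frac Yy\Big)^{1/2}+\int_y^Y\frac{C_k\delta^2}{t^{k+2}}\Big(\frac ty\Big)^{1/2}dt,$$
which gives \eqref{eq:gronwall}. Equation \eqref{eq:ode} then shows, by induction on $m\geq1$, that $\partial_y^m\partial_x^kf=O(\delta^2y^{-m-k-1})$. Hence, along some sequence $Y\to\infty$, the maps $\Phi^Y$ converge smoothly on compact sets to a development which satisfies \eqref{eq:dev}.

Two developments of $\theta$ with the same value at $i$ agree on the line $x=0$. Their values at $x+iY$ are therefore at distance $O(|x|/Y)$. The vector field $\kappa^{-1}(v)$ has covariant derivative at most $C|v|$, so for small $\delta$ the flow of our differential equation from height $Y$ down to height $y$ has Lipschitz constant at most $(Y/y)^{1/2}$. Letting $Y\to\infty$, we see that the two developments agree at $x+iy$. Continuity follows from uniqueness and from the uniform bounds \eqref{eq:dev}.
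\end{proof}

Let $Z\cong\Sigma\times P$ be the compact space of the pairs $\zeta=(\theta,\Phi)$, where $\Phi$ is a development of $\theta$. The group $\Gamma$ acts continuously on it by $\zeta\gamma=(\theta\gamma,\Phi\circ\gamma)$. We define
$$L_\delta=(Z\times\mh)/\sim,\qquad\text{where }(\zeta\gamma,z)\sim(\zeta,\gamma z).$$
This space is compact and metrizable, because the action of $\Gamma$ on $\mh$ is proper and cocompact. With $\Sigma$ in place of $Z$, the same formula gives a version of Sullivan's solenoidal surface \cite{Su2}.

To find charts, let $T=\{\zeta\in Z\ |\ \theta_0=0\}$. The translation by $t$ adds $t$ to $\theta_0$, so $T$ is a cross-section for the action of the translations on $Z$. If $V\subset\mh$ is a disc of diameter less than $2\pi$ on which $y$ varies by a factor less than $q^n$, then $T\times V$ embeds as an open subset of $L_\delta$, and these subsets cover $L_\delta$. The transition maps have the form $(\zeta,z)\mapsto(\zeta\gamma,\gamma^{-1}z)$, where the condition $(\theta\gamma)_0=0$ makes $\gamma$ locally a continuous function of $\zeta$ alone. So $L_\delta$ is a lamination, whose leaves are covered by the half-planes $\{\zeta\}\times\mh$. The fields $D_1$, $D_2$, the map $\Phi$ and the elements of $\cB^k$ all descend to $L_\delta$.

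\subsection{Correcting the developments}

By \eqref{eq:dev}, the map $\pi\circ\Phi$ has derivative of order $\delta$ and is holomorphic up to an error of order $\delta^2$. We remove this error by perturbing both the map and the complex structure of the leaves.

For $v\in\mc^n$, let $\Pi(p,v)\in P$ be the image of $p$ under the time-one flow of the vector field $\kappa^{-1}(v)$.

\begin{teo}\label{teo:correction}
If $\delta$ is small enough, there are $\xi\in\cB^2(\mc^n)$ and $\nu\in\cB^1(\mc)$ with $\|\xi\|_2+\|\nu\|_1\leq C\delta$ such that:
\begin{enumerate}
\item $L_\delta$ is a compact Riemann surface lamination for the complex structure whose $(1,0)$-forms are the multiples of $dx+(i+\nu)dy$, and its functions of class $C^2$ are the same as in the charts $T\times V$;
\item $F_\delta=\pi\circ\Pi(\Phi,\delta\xi)$ is an immersed laminated curve for this structure;
\item every complex line in $TX$ is the image under $dF_\delta$ of the tangent line of a leaf.
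\end{enumerate}
\end{teo}
\begin{proof}
For $A\in\mc^n\oplus\mathfrak u(n)$, with first component $A'$, and $\dot v\in\mc^n$, we can write
$$\vartheta\big(d\Pi_{(p,v)}(\kappa^{-1}A,\dot v)\big)=A'+\dot v+\rho(p,v)(A,\dot v),$$
where $\rho(p,v)$ is a real linear map which depends smoothly on $(p,v)$ and vanishes for $v=0$. Given $\xi$ in the unit ball of $\cB^2$, put $\Psi=\Pi(\Phi,\delta\xi)$. Then
\begin{equation}\label{eq:deriv}
\vartheta(D_1\Psi)=\delta\big(a+D_1\xi+N_1(\xi)\big),\qquad\vartheta(D_2\Psi)=\delta\big(ia+D_2\xi+N_2(\xi)\big),
\end{equation}
where
\begin{align*}
N_1(\xi)&=\delta^{-1}\vartheta(D_1\Phi)-a+\rho(\Phi,\delta\xi)\big(\delta^{-1}\kappa(D_1\Phi),D_1\xi\big),\\
N_2(\xi)&=\rho(\Phi,\delta\xi)(ia,D_2\xi).
\end{align*}
As $\rho(p,0)=0$, the function $\delta^{-1}\rho(p,\delta v)$ has all its derivatives bounded independently of $\delta$ on bounded sets. Together with \eqref{eq:dev}, this shows that $N_1$ and $N_2$ map the unit ball of $\cB^2$ into the ball of radius $C\delta$ of $\cB^1$, with Lipschitz constant at most $C\delta$.

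We want to solve
\begin{equation}\label{eq:CR}
\vartheta(D_2\Psi)=(i+\nu)\,\vartheta(D_1\Psi).
\end{equation}
By \eqref{eq:deriv}, this is the equation
$$\cD\xi-\nu a=Q(\xi,\nu),\qquad\text{where }Q(\xi,\nu)=\nu D_1\xi+(i+\nu)N_1(\xi)-N_2(\xi).$$
We have $\|Q(0,0)\|_1\leq C\delta$, and on the ball of radius $r\leq1$ of $\cB^2\times\cB^1$ the map $Q$ has Lipschitz constant at most $C(r+\delta)$. Let $R$ be the operator of Proposition \ref{prop:inverse}. If $r$ is a sufficiently large fixed multiple of $\delta$ and $\delta$ is small, then $R\circ Q$ is a contraction of the ball of radius $r$ into itself. Its fixed point $(\xi,\nu)$ solves \eqref{eq:CR}.

Let us prove (1). The form $dx+(i+\nu)dy$ is proportional to $dz+\mu\,d\bar z$, where $\mu=i\nu/(2-i\nu)$ is small in $\cB^1$. In a chart $T\times V$, we multiply $\mu$ by a cut-off function of $z$ and take, for each $\zeta$, the normalized solution of the Beltrami equation on $\mc$. This solution depends continuously on $\zeta$ by \cite{AB}. By Schauder theory it is a diffeomorphism of class $C^{2,1/2}$, with local bounds independent of $\zeta$, so its derivatives of order at most $2$ are continuous in $\zeta$ as well. These solutions provide the holomorphic charts.

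For (2), note that $dF_\delta=\Psi\circ\Psi^*\vartheta$ and that the frame $\Psi$ is complex linear. Thus \eqref{eq:CR} reads
$$dF_\delta=\partial_xF_\delta\cdot\big(dx+(i+\nu)dy\big),$$
where complex numbers act on $TX$ through $J$. So $F_\delta$ is holomorphic on each leaf. It is of class $C^2$, and it is an immersion because $|D_1F_\delta|\geq\delta(\frac1{3q}-C\delta)>0$ by \eqref{eq:deriv} and Lemma \ref{lem:bands}(2).

For (3), fix $\theta$ and consider the map $G$ from $P$ to the bundle $\mathbb P(TX)$ of complex tangent lines which sends $p$ to the image of $dF_\delta$ at the point $((\theta,p),i)$. It is continuous and, by \eqref{eq:deriv}, it lies within distance $C\delta$ of the map $G_0(p)=\mc\cdot p(a_\theta(i))$. The latter is a surjective submersion which does not depend on $\delta$. Choose finitely many closed coordinate balls in $\mathbb P(TX)$ over which $G_0$ has a section and such that the concentric balls of half the radius cover $\mathbb P(TX)$. On each ball, the composition of the section with $G$ is $C\delta$-close to the identity. By Brouwer's theorem its image contains the smaller ball when $\delta$ is small. Hence $G$ is onto.
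\end{proof}

This proves Theorem \ref{teo:A}.

\begin{rem}
By \eqref{eq:deriv}, the metric induced by $F_\delta$ on a leaf is comparable to $\delta^2y^{-2}|dz|^2$. So the leaves are complete and their universal covers are bi-Lipschitz to the hyperbolic plane. Their second fundamental forms are bounded because $L_\delta$ is compact.
\end{rem}

\subsection{Degrees of forms on the laminations}

For a real $2$-form $\beta$ on $X$ we put $\tr_g\beta=\sum_k\beta(v_k,Jv_k)$, where $v_1,\ldots,v_n$ is a unitary basis. Thus $n\beta\wedge\omega^{n-1}=(\tr_g\beta)\,\omega^n$. We equip the leaves of $L_\delta$ with the positive area form
$$\lambda_\delta=\delta^2\sigma\,\frac{dx\wedge dy}{y^2}.$$
The next result says that, up to $dd^c$-exact forms, $L_\delta$ sees little more than the trace of $\beta$.

\begin{prop}\label{prop:trace}
For each smooth real $2$-form $\beta$ on $X$ there are a constant $C_\beta$ and, for each small $\delta$, a real function $u$ of class $C^2$ on $L_\delta$ such that
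$$\big|F_\delta^*\beta+dd^cu-(\tr_g\beta\circ F_\delta)\,\lambda_\delta\big|\leq C_\beta\,\delta\,\lambda_\delta.$$
In particular, if $\tr_g\beta<0$ everywhere, then $\beta$ is negative on $F_\delta$ for all small $\delta$.
\end{prop}
\begin{proof}
For $p\in P$, the real quadratic form $v\mapsto\beta(pv,Jpv)$ is invariant under $v\mapsto iv$. Hence it equals $v^*H(p)v$ for a Hermitian matrix $H(p)$, which is smooth in $p$ and has trace $\tr_g\beta(\pi(p))$. The frames $\Psi$ and $\Phi$ are at distance $O(\delta)$, so \eqref{eq:deriv} gives
$$F_\delta^*\beta(D_1,D_2)=\delta^2\,a^*H(\Phi)a+O(\delta^3).$$
With $U$ as in Lemma \ref{lem:potential}, we put $u=-\delta^2\tr\big(H(\Phi)U\big)$. The derivatives of $H(\Phi)$ of orders $1$ and $2$ with respect to $D_1$, $D_2$ are $O(\delta)$ by Proposition \ref{prop:dev}. Since $y^2\Delta=D_1^2+D_2^2-D_2$, we get
$$y^2\Delta u=-\delta^2\,a^*H(\Phi)a+\delta^2\sigma\tr H(\Phi)+O(\delta^3).$$
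In the frame $D_1,D_2$, the complex structure of the leaves differs from the standard one by a matrix which is $O(\delta)$ together with its first derivatives, while the derivatives of $u$ of order at most $2$ are $O(\delta^2)$. Therefore $dd^cu(D_1,D_2)=y^2\Delta u+O(\delta^3)$. Adding up, we find
$$(F_\delta^*\beta+dd^cu)(D_1,D_2)=\delta^2\sigma\,(\tr_g\beta\circ F_\delta)+O(\delta^3).$$
We conclude because $\lambda_\delta(D_1,D_2)=\delta^2\sigma$ and $\sigma$ has a positive lower bound.
\end{proof}

The operator $\varphi\mapsto\tr_gdd^c\varphi$ is elliptic, of index zero, and by the maximum principle its kernel consists of the constants. As in \cite{Gau}, the kernel of its adjoint is spanned by a smooth positive probability measure $m=f\omega^n$. Thus $m$ is the only probability measure for which $\int\tr_g(dd^c\varphi)\,dm=0$ for all smooth $\varphi$, and the image of the operator consists of the functions whose integral against $m$ is zero. The metric $f^{1/(n-1)}\omega$ is the \emph{Gauduchon metric} conformal to $\omega$, and $f\omega^{n-1}$ is its \emph{Gauduchon form}.

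\begin{teo}\label{teo:gauduchon}
For each small $\delta$, let $\Theta_\delta$ be any harmonic current on $L_\delta$ such that $\Theta_\delta(\lambda_\delta)=1$. Then, for every smooth real $2$-form $\beta$ on $X$,
$$\lim_{\delta\to0}\Theta_\delta(F_\delta^*\beta)=n\int_X\beta\wedge f\omega^{n-1}.$$
Moreover, given $\varepsilon>0$, the image of every leaf of $L_\delta$ is $\varepsilon$-dense in $X$ if $\delta$ is small enough.
\end{teo}
\begin{proof}
Define a probability measure $m_\delta$ on $X$ by $\int\varphi\,dm_\delta=\Theta_\delta((\varphi\circ F_\delta)\lambda_\delta)$. By Proposition \ref{prop:trace},
$$\Theta_\delta(F_\delta^*\beta)=\int_X\tr_g\beta\,dm_\delta+O(\delta).$$
For $\beta=dd^c\varphi$ the left-hand side vanishes. So every weak limit point of the measures $m_\delta$ equals $m$, and the first claim follows. The closure of a leaf is itself a compact lamination, so by Lemma \ref{lem:HB} it supports a harmonic current of $L_\delta$. Since $m$ has full support, the second claim follows from the convergence of $m_\delta$ to $m$ for arbitrary choices of $\Theta_\delta$.
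\end{proof}

\section{Laminated curves and complex structures}

In this section $J$ is integrable and $\omega$ is a Hermitian form on $X$. A function is \emph{quasi-plurisubharmonic} if it is locally the sum of a plurisubharmonic function and a smooth one; it is upper semicontinuous, and we require that it is not identically $-\infty$.

\begin{defi}
A smooth real $(1,1)$-form $\alpha$ is \emph{pseudo-effective} if $\alpha+dd^c\varphi\geq0$, in the sense of currents, for some quasi-plurisubharmonic function $\varphi$. It is \emph{nef} if for each $\varepsilon>0$ there is a smooth function $\varphi$ such that $\alpha+\varepsilon\omega+dd^c\varphi\geq0$.
\end{defi}

When $\alpha$ is closed these are the usual notions for its Bott--Chern class. We will not assume that $\alpha$ is closed.

\subsection{Pseudo-effective forms}

We need the following duality statement, which is Lemme 3.3 of \cite{La}.

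\begin{teo}[Lamari]\label{teo:lamari}
A smooth real $(1,1)$-form $\alpha$ is pseudo-effective if and only if $\int_X\alpha\wedge\omega_0^{n-1}\geq0$ for every Hermitian form $\omega_0$ such that $dd^c\omega_0^{n-1}=0$.
\end{teo}

Theorem \ref{teo:B} is the case of closed forms in the next statement.

\begin{teo}\label{teo:psef}
For a smooth real $(1,1)$-form $\alpha$ on $X$, exactly one of the following holds:
\begin{enumerate}
\item $\alpha$ is pseudo-effective;
\item $\alpha$ is negative on a covering laminated curve.
\end{enumerate}
In the second case the curve can be chosen to be immersed and tangent to every complex line in $TX$.
\end{teo}
\begin{proof}
Suppose that both hold, so that $\alpha+dd^c\varphi\geq0$ on $X$ and $F^*\alpha+dd^cu<0$ on $L$. The function $v=\varphi\circ F-u$ is upper semicontinuous and, as $F$ is onto, it is not identically $-\infty$. Hence it attains a finite maximum at some $l\in L$. Choose $\varepsilon>0$ such that $F^*(\alpha+\varepsilon\omega)+dd^cu<0$ at $l$, and a smooth function $h$ near $F(l)$ with $dd^ch=\alpha+\varepsilon\omega$ at that point. Then $\varphi+h$ is plurisubharmonic near $F(l)$. On the plaque through $l$, near $l$, the function
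$$v=(\varphi+h)\circ F-(h\circ F+u)$$
is the sum of a subharmonic function and of a strictly subharmonic function of class $C^2$. Such a sum has no finite local maximum, and we get a contradiction.

Suppose now that $\alpha$ is not pseudo-effective. If $n=1$, then $\int_X\alpha<0$ and we take $L=X$. If $n\geq2$, Theorem \ref{teo:lamari} gives a Hermitian metric $g$ whose form $\omega_0$ satisfies $dd^c\omega_0^{n-1}=0$ and $\int_X\alpha\wedge\omega_0^{n-1}<0$. For this metric the measure $m$ is a constant multiple of $\omega_0^n$, so $c=\int_X\tr_g\alpha\,dm$ is negative. The function $c-\tr_g\alpha$ has zero integral against $m$, hence there is a smooth $\varphi$ such that
$$\tr_g(\alpha+dd^c\varphi)=c<0.$$
We apply the construction of Section \ref{sec:ac} to $g$. By Proposition \ref{prop:trace}, the form $\alpha+dd^c\varphi$, and therefore $\alpha$, is negative on $F_\delta$ for small $\delta$. The remaining properties of $F_\delta$ are given by Theorem \ref{teo:correction}.
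\end{proof}

\subsection{Nef forms}

This subsection contains the proof of Theorem \ref{teo:C}. We first reduce nefness to pseudo-effectivity on subvarieties. The argument is due to P\u{a}un \cite{Pa} (see also \cite{DP}); we include it because our forms need not be closed. It uses three standard facts.

\begin{enumerate}
\item[(a)] If $W\subset X$ is an irreducible analytic subset, there are a compact complex manifold $Y$, a surjective holomorphic map $f:Y\to W$ which is an isomorphism over the complement of a proper analytic subset, and a quasi-plurisubharmonic function $\chi$ on $Y$ such that $f^*\omega+dd^c\chi$ dominates a Hermitian form. One takes an embedded resolution by blow-ups with smooth centres \cite{BM}, and for $\chi$ a combination of the logarithms of the norms of sections defining the exceptional divisors.
\item[(b)] Let $\beta$ be a smooth real $(1,1)$-form and $\varphi$ a quasi-plurisubharmonic function on a compact complex manifold. If $\beta+dd^c\varphi$ dominates a Hermitian form, then the same is true for some quasi-plurisubharmonic function which is smooth outside a proper analytic subset. This is part of Demailly's regularization theorem \cite{Dem}.
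\item[(c)] For each proper analytic subset $A'\subset X$ there is a quasi-plurisubharmonic function on $X$ which is smooth outside $A'$ and tends to $-\infty$ along $A'$ (see \cite[Lemma 2.1]{DP}).
\end{enumerate}

\begin{lemma}\label{lem:paun}
Suppose that $f^*\alpha$ is pseudo-effective for every holomorphic map $f$ from a compact complex manifold to $X$. Then $\alpha$ is nef.
\end{lemma}
\begin{proof}
Fix $\varepsilon>0$ and put $\beta=\alpha+\varepsilon\omega$. We call a smooth function $\varphi$, defined on a locally closed submanifold of $X$, \emph{admissible} if $\beta+dd^c\varphi>0$ on it. We show, by induction on $d=\dim A$, that each closed analytic subset $A\subset X$ has an open neighborhood carrying an admissible function. The case $A=X$ proves the lemma, and the case of finite sets is clear.

Let $W$ be an irreducible component of $A$ of dimension $d>0$, and take $f$ and $\chi$ as in (a). By hypothesis $f^*\alpha+dd^c\varphi\geq0$ for some $\varphi$, so $f^*\beta+dd^c(\varphi+\varepsilon\chi)$ dominates a Hermitian form. We apply (b) and do the same for all the components of dimension $d$. We obtain an analytic subset $A'\subset A$ of dimension less than $d$, containing the singular set and the other components of $A$, and a smooth function $\psi$ on $A-A'$ which is bounded above and satisfies $\beta+dd^c\psi\geq c\,\omega$ there for some $c>0$. After adding a small multiple of the function given by (c), we may suppose that $\psi$ is admissible on $A-A'$ and tends to $-\infty$ along $A'$.

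By induction there is an admissible function $\varphi'$ on a neighborhood $V$ of $A'$. Choose a neighborhood $V_1$ of $A'$ with closure in $V$, and subtract a constant from $\varphi'$ so that $\varphi'<\psi-2$ on $A\cap\partial V_1$. Then choose a neighborhood $V_2$ of $A'$ with closure in $V_1$ and so small that $\psi<\varphi'-2$ on $A\cap\partial V_2$. If $A'$ is empty we take all these sets to be empty.

Extend $\psi$ smoothly to a neighborhood in $X$ of the compact set $A-V_2$ and add a large multiple of the squared distance to $A$. The result, still denoted by $\psi$, is admissible on a smaller neighborhood of $A-V_2$ in $X$. We now take $\varphi'$ on $V_2$, the function $\psi$ outside $V_1$, and in between a regularized maximum of $\varphi'$ and $\psi$ which equals the true maximum where they differ by more than $1$. On a small enough neighborhood of $A$ these functions glue to an admissible one.
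\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:C}]
We prove the statement for an arbitrary smooth real $(1,1)$-form $\alpha$.

Suppose that $F^*\alpha+dd^cu<0$ on a laminated curve $F:L\to X$. As $L$ is compact, $F^*(\alpha+\varepsilon\omega)+dd^cu<0$ for some $\varepsilon>0$. If $\alpha$ were nef, there would be a smooth $\varphi$ with $\alpha+\varepsilon\omega+dd^c\varphi\geq0$. Then $dd^c(\varphi\circ F-u)>0$ on the whole of $L$, which is impossible at a maximum point of $\varphi\circ F-u$.

Conversely, suppose that $\alpha$ is not nef. By Lemma \ref{lem:paun} there is a holomorphic map $f:Y\to X$, defined on a compact complex manifold of positive dimension, such that $f^*\alpha$ is not pseudo-effective. By Theorem \ref{teo:psef}, $f^*\alpha$ is negative on a laminated curve $F:L\to Y$. Then $\alpha$ is negative on the laminated curve $f\circ F$.
\end{proof}

\begin{cor}\label{cor:seshadri}
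The Bott--Chern class of a closed real $(1,1)$-form $\alpha$ on a compact Hermitian manifold $(X,\omega)$ contains a K\"ahler form if and only if, for some $\varepsilon>0$, the form $\alpha-\varepsilon\omega$ is negative on no laminated curve.
\end{cor}
\begin{proof}
The class contains a K\"ahler form if and only if $\alpha-\varepsilon\omega$ is nef for some $\varepsilon>0$. We apply the above proof to this form.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} L. Ahlfors, L. Bers, \emph{Riemann's mapping theorem for variable metrics}, Ann. of Math. 72 (1960), 385--404.

\bibitem{BM} E. Bierstone, P. Milman, \emph{Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant}, Invent. Math. 128 (1997), 207--302.

\bibitem{BDPP} S. Boucksom, J.-P. Demailly, M. P\u{a}un, T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013), 201--248.

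\bibitem{BS} S. Bu, W. Schachermayer, \emph{Approximation of Jensen measures by image measures under holomorphic functions and applications}, Trans. Amer. Math. Soc. 331 (1992), 585--608.

\bibitem{Dem} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992), 361--409.

\bibitem{DP} J.-P. Demailly, M. P\u{a}un, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004), 1247--1274.

\bibitem{DPS} J.-P. Demailly, T. Peternell, M. Schneider, \emph{Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. 3 (1994), 295--345.

\bibitem{De1} B. Deroin, \emph{Examples of almost-holomorphic and totally real laminations in complex surfaces}, Topology 45 (2006), 495--512.

\bibitem{De2} B. Deroin, \emph{Laminations dans les espaces projectifs complexes}, J. Inst. Math. Jussieu 7 (2008), 67--91.

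\bibitem{El} K.D. Elworthy, \emph{Stochastic differential equations on manifolds}, London Math. Soc. Lecture Note Ser. 70, Cambridge Univ. Press, 1982.

\bibitem{FSW} J.E. Forn{\ae}ss, N. Sibony, E.F. Wold, \emph{Examples of minimal laminations and associated currents}, Math. Z. 269 (2011), 495--520.

\bibitem{Ga} L. Garnett, \emph{Foliations, the ergodic theorem and Brownian motion}, J. Funct. Anal. 51 (1983), 285--311.

\bibitem{Gau} P. Gauduchon, \emph{Le th\'eor\`eme de l'excentricit\'e nulle}, C. R. Acad. Sci. Paris S\'er. A 285 (1977), 387--390.

\bibitem{Gh} \'E. Ghys, \emph{Laminations par surfaces de Riemann}, in: Dynamique et g\'eom\'etrie complexes, Panor. Synth\`eses 8, Soc. Math. France, 1999, 49--95.

\bibitem{Gr} M. Gromov, \emph{Topological invariants of dynamical systems and spaces of holomorphic maps I}, Math. Phys. Anal. Geom. 2 (1999), 323--415.

\bibitem{HL} R. Harvey, H.B. Lawson, \emph{An intrinsic characterization of K\"ahler manifolds}, Invent. Math. 74 (1983), 169--198.

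\bibitem{Kl} S. Kleiman, \emph{Toward a numerical theory of ampleness}, Ann. of Math. 84 (1966), 293--344.

\bibitem{La} A. Lamari, \emph{Courants k\"ahl\'eriens et surfaces compactes}, Ann. Inst. Fourier 49 (1999), 263--285.

\bibitem{Pa} M. P\u{a}un, \emph{Sur l'effectivit\'e num\'erique des images inverses de fibr\'es en droites}, Math. Ann. 310 (1998), 411--421.

\bibitem{Po} E. Poletsky, \emph{Holomorphic currents}, Indiana Univ. Math. J. 42 (1993), 85--144.

\bibitem{RU} W. Ramey, D. Ullrich, \emph{Bounded mean oscillation of Bloch pull-backs}, Math. Ann. 291 (1991), 591--606.

\bibitem{Ro} J.-P. Rosay, \emph{Poletsky theory of disks on holomorphic manifolds}, Indiana Univ. Math. J. 52 (2003), 157--169.

\bibitem{Su} D. Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. 36 (1976), 225--255.

\bibitem{Su2} D. Sullivan, \emph{Linking the universalities of Milnor--Thurston, Feigenbaum and Ahlfors--Bers}, in: Topological methods in modern mathematics, Publish or Perish, 1993, 543--564.

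\bibitem{WN} D. Witt Nystr\"om, \emph{Duality between the pseudoeffective and the movable cone on a projective manifold}, with an appendix by S. Boucksom, J. Amer. Math. Soc. 32 (2019), 675--689.

\end{thebibliography}

\end{document}
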